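\documentclass{amsart}
\usepackage{amssymb, amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\newtheorem*{criterion}{Fixed Point Criterion for Coxeter Groups}
\newtheorem*{mainthm}{Sharp Fixed Point Theorem for Coxeter Groups}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\FA}{\mathrm{FA}}
\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\Lk}{\operatorname{Lk}}
\newcommand{\midp}{\operatorname{mid}}
\newcommand{\sm}{\smallsetminus}

\begin{document}

\title{A Sharp Fixed Point Theorem for Coxeter Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
If any $n+1$ standard generators of a Coxeter group generate a finite subgroup, then Helly's theorem gives a fixed point for every action of the group on an $n$-dimensional $\CAT(0)$ complex. In 2006, Barnhill conjectured the converse and proved it for $n\le 2$. We prove it for all $n$. Either Helly's theorem applies, or the group splits as a nonpositively curved simplex of special subgroups of dimension at most $n$. We also determine the maximal subgroups with this fixed point property, and obtain the same sharp criterion for Kac--Moody groups over finite fields. The main tool is that a $\CAT(1)$ complex modelled on one non-obtuse simplex remains $\CAT(1)$ when the dihedral angles of the simplex are opened towards $\pi/2$.
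\end{abstract}

\maketitle

\section*{Introduction}

A group has \emph{property $\FA_n$} if it fixes a point whenever it acts by cellular isometries on a $\CAT(0)$ complex of dimension at most $n$. We take the complexes to be piecewise Euclidean, with finitely many shapes of cells. For $n=1$ this is Serre's property FA \cite{Ser}. Farb introduced the general property and showed how to establish it with Helly's theorem \cite{Far}; see \cite{BBBS} for recent results on lattices in Lie groups.

Let $(W,S)$ be a Coxeter system with $S$ finite. Call $S$ \emph{$k$-spherical} if every subset with at most $k$ elements generates a finite group. Serre observed that $W$ has property FA when $S$ is $2$-spherical. Otherwise $W$ is visibly an amalgam of special subgroups, and Mihalik and Tschantz used these amalgams to find the maximal FA subgroups of $W$ \cite{MT}. Barnhill extended Serre's observation to all dimensions \cite{Bar}.

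\begin{criterion}[Serre, Barnhill]
If $S$ is $(n+1)$-spherical, then $W$ has property $\FA_n$.
\end{criterion}

Barnhill's \emph{$\FA_n$ conjecture} asserts that this criterion is also necessary. To prove it, one must turn a single infinite special subgroup of rank $n+1$ into an action of the whole group in dimension $n$. The Davis complex does not serve, since its dimension is the largest rank of a finite special subgroup. Barnhill proposed a splitting of $W$ as a simplex of special subgroups and conjectured that it is nonpositively curved. She verified this for triangles by computing Gersten--Stallings angles, which settles $n=2$. We know of no earlier proof of the $\FA_n$ conjecture for any $n\ge3$. Our main result proves it for every $n$.

\begin{mainthm}
Let $(W,S)$ be a Coxeter system with $S$ finite, and let $n\geq1$. Then $W$ has property $\FA_n$ if and only if $S$ is $(n+1)$-spherical. If it is not, then $W$ splits nontrivially as a nonpositively curved simplex of special subgroups of dimension at most $n$. (The full statement is in Section \ref{s: fixed points}.)
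\end{mainthm}

We deduce that the maximal $\FA_n$ subgroups of $W$ are the conjugates of the subgroups generated by maximal $(n+1)$-spherical subsets (Theorem \ref{t: subgroups}). The construction works for every building, so it also decides which split Kac--Moody groups over finite fields have $\FA_n$ (Corollary \ref{c: KM}). The role of sphericity in other rigidity and finiteness properties of these groups is studied in \cite{Mar}.

Our main result resembles Lai's effective compactness theorem for actions of Coxeter groups on hyperbolic space \cite{Lai}. Lai arranges the fixed points of the finite dihedral special subgroups along a tree. Either Helly's theorem gives a point almost fixed by all generators, or the tree displays a special splitting, and the estimates do not depend on the relators. We prove a similar alternative for exact fixed points, with $n$-dimensional complexes in place of trees. Independence of the relators is again the point. We metrize the splitting attached to $T\subset S$ as though each generator outside $T$ commuted with all the others. What makes this legitimate is a monotonicity theorem (Theorem \ref{t: monotone}): opening the dihedral angles of a non-obtuse model simplex preserves the $\CAT(1)$ condition.

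The monotonicity theorem is related to Moussong's thesis \cite{Mou}, which also deforms piecewise spherical metrics, but for simplices with edges of length at least $\pi/2$. Our edges have length at most $\pi/2$. Low-dimensional complexes with such short edges were analysed by Charney and Davis \cite{CD} and by Elder and McCammond \cite{EM}. The stability of short closed geodesics that we use is in the spirit of Bowditch \cite{Bow}, and we prove it by the midpoint iteration of Birkhoff and of Alexander and Bishop \cite{AlB}.

\subsection*{Summary}
Section \ref{s: coxeter} describes the special splittings and shows that their developments are contractible. Section \ref{s: complexes} puts metrics on complexes whose vertices have types, and collects the facts about curvature that we quote.

The next three sections do not involve groups. In Section \ref{s: variation}, we show that opening the dihedral angles cannot shorten a closed geodesic to first order. In Section \ref{s: survive}, we show that a short circle still obstructs the $\CAT(1)$ condition after a small change of metric. Section \ref{s: monotone} combines the two into the monotonicity theorem.

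In Section \ref{s: splittings}, we apply monotonicity to buildings and prove that the special splittings are nonpositively curved. Section \ref{s: fixed points} contains the main result and its consequences.

\section{Coxeter groups and buildings}
\label{s: coxeter}

\subsection{Notation}
The following symbols are used throughout.

\begin{center}
\begin{tabular}{ll}
$(W,S)$ & Coxeter system, with $S$ finite\\
$m_{ss'}$ & order of $ss'$\\
$W_T$ & special subgroup generated by $T\subset S$\\
$B^W$ & cosine matrix, with entries $-\cos(\pi/m_{ss'})$\\
$B_T$ & principal submatrix of $B$ indexed by $T$\\
$\Delta$ & simplicial complex of a building of type $(W,S)$\\
$X_T$ & full subcomplex of $X$ on the vertices with type in $T$
\end{tabular}
\end{center}

\noindent Inequalities between vectors or matrices are always meant \emph{entry by entry}. We write $S\sm s$ for $S\sm\{s\}$.

\subsection{Overview of buildings}
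A subset $T\subset S$ is \emph{spherical} if $W_T$ is finite. This happens exactly when $B^W_T$ is positive definite.

Buildings need not be thick or locally finite. The vertices of type $s$ in the complex $\Delta$ of a building are the residues of type $S\sm s$, and vertices span a simplex when the residues share a chamber. For the main theorem one needs only the \emph{Coxeter complex}, whose chambers are the elements of $W$ and whose residues of type $T$ are the cosets $wW_T$. We use the following facts from \cite{AB}, \cite{Dav98} and \cite[Chapter 18]{Dav}.

\begin{enumerate}
\item[(B1)] A residue of type $T$ is a building of type $(W_T,T)$. A nonempty intersection of residues of types $T$ and $U$ is a residue of type $T\cap U$. The link of a vertex of $\Delta$ is the complex of the corresponding residue.
\item[(B2)] If $S=S_1\sqcup S_2$ and $S_1$ commutes with $S_2$, then $\Delta$ is the join of the complexes of buildings of types $(W_{S_1},S_1)$ and $(W_{S_2},S_2)$.
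\item[(B3)] If $W$ is finite, then $\Delta$ is $\CAT(1)$ in the metric for which apartments are unit spheres.
\item[(B4)] The \emph{Davis realization} of a building, which is the order complex of the poset of its residues of spherical type, is contractible.
\end{enumerate}

\subsection{Special splittings}

\begin{defn}
\label{d: splitting}
We say that $W$ \emph{splits nontrivially as a nonpositively curved $d$-simplex of special subgroups} if it acts by simplicial isometries on a piecewise Euclidean $\CAT(0)$ complex, with a $d$-simplex as strict fundamental domain, and the stabilizers of the faces of this simplex are proper special subgroups.
\end{defn}

The candidates, which are those of \cite{Bar}, are the subcomplexes $\Delta_T$ of the Coxeter complex. The group $W$ acts on $\Delta_T$ preserving types, and a simplex of dimension $|T|-1$ is a strict fundamental domain. The face of this simplex with vertex types $U\ne\emptyset$ has stabilizer $W_{S\sm U}$.

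\begin{exa}
If $T=\{s,s'\}$ and $m_{ss'}=\infty$, then $\Delta_T$ is the Bass--Serre tree of the splitting $W=W_{S\sm s}*_{W_{S\sm T}}W_{S\sm s'}$.
\end{exa}

\begin{prop}
\label{p: contractible}
Let $\Delta$ be the complex of a building of type $(W,S)$. If $W_T$ is infinite, then $\Delta_T$ is contractible.
\end{prop}

\begin{proof}
Each vertex of $\Delta_T$ is a residue, and the Davis realization of that residue is a subcomplex of the Davis realization of the building. These subcomplexes form a cover, because every spherical subset of $S$ omits an element of $T$. By (B1) and (B4), their nonempty intersections are contractible. The nerve of the cover is $\Delta_T$. The result follows from (B4) and the nerve theorem \cite[Theorem 10.6]{Bj}.
\end{proof}

\section{Complexes modelled on one simplex}
\label{s: complexes}

Until Section \ref{s: splittings}, the letter $S$ denotes any finite set.

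\subsection{Angle matrices}

\begin{defn}
An \emph{angle matrix} is a real symmetric matrix $B$ indexed by $S$, with diagonal entries $1$ and all other entries in $[-1,0]$. It is
\begin{itemize}
\item \emph{spherical} if it is positive definite;
\item \emph{Euclidean} if it is positive semidefinite, singular and irreducible;
\item \emph{hyperbolic} if $|S|\ge3$ and it is the Gram matrix of the inward unit normals of a compact simplex in $\Hyp^{|S|-1}$.
\end{itemize}
\end{defn}

By the Perron--Frobenius theorem, the kernel of a Euclidean angle matrix is spanned by a unit vector $v$ with positive entries. In all three cases the proper principal submatrices are spherical.

\begin{lemma}[Stieltjes]
\label{l: inverse}
If $B$ is a spherical angle matrix and $By\ge0$, then $y\ge0$. Equivalently, $B^{-1}\ge0$.
\end{lemma}

\begin{proof}
Write $y=y^+-y^-$, where $y^\pm\ge0$ have disjoint supports. Then $y^-\cdot By^+\le0$, so $0\le y^-\cdot By\le -\,y^-\cdot By^-$. Hence $y^-=0$.
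\end{proof}

Each of these matrices is the Gram matrix of the inward unit normals of a simplex $\sigma(B)$. Its dihedral angles are $\arccos(-B_{ss'})$, so increasing $B$ opens the angles. The vertex opposite the facet indexed by $s$ has \emph{type} $s$.

We need coordinates in the first two cases. Let $(e_s)$ be the standard basis of $\R^S$. If $B$ is spherical, give $\R^S$ the inner product $G(x,y)=x\cdot B^{-1}y$ and put
$$\sigma(B)=\{x\ge0 : G(x,x)=1\}.$$
If $B$ is Euclidean, put $\sigma(B)=\{x\ge0: v\cdot x=1\}$, and measure tangent vectors with the inverse of $B|_{v^\perp}$. In both cases the facet $x_s=0$ has inward unit normal $Be_s$. Radial projection identifies all of these simplices with one another, preserving types.

\subsection{Metrics on typed complexes}

\begin{defn}
An \emph{$S$-complex} is a simplicial complex $X$ whose vertices have types in $S$, with distinct types on adjacent vertices. We write $X(B)$ for $X$ with the path metric in which each simplex is isometric, preserving types, to a face of $\sigma(B)$.
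\end{defn}

We do not require $X$ to be pure, connected or locally finite. A complex is $\CAT(1)$ if each of its components is. The link of a vertex $p$ of type $s$ is an $(S\sm s)$-complex, and its angular metric is that of $\Lk(p)(B_{S\sm s})$. The \emph{link condition} says that all vertex links are $\CAT(1)$.

Put $\kappa=1,0,-1$ according as $B$ is spherical, Euclidean or hyperbolic, and suppose that $K=X(B)$ is connected. Since $K$ has finitely many shapes of cells, the following results from \cite{BH} apply.

\begin{enumerate}
\item[(C1)] $K$ is a complete geodesic space, and each geodesic segment is a finite concatenation of segments lying in simplices \cite[Chapter I.7]{BH}.
\item[(C2)] $K$ is locally $\CAT(\kappa)$ if and only if it satisfies the link condition. If this holds, $\kappa\le0$, and $K$ is simply connected, then $K$ is $\CAT(\kappa)$ \cite[II.5.2, II.5.4]{BH}.
\end{enumerate}

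Now let $\kappa=1$, and assume the link condition. Let $\rho(K)$ be the largest $\rho\le\pi$ such that points at distance less than $\rho$ are joined by a unique geodesic.

\begin{enumerate}
\item[(C3)] We have $\rho(K)>0$, and $K$ is $\CAT(1)$ if and only if $\rho(K)=\pi$. If $\rho(K)<\pi$, then $K$ contains an isometrically embedded circle of length $2\rho(K)$ \cite[II.4.16--4.17, II.5.4]{BH}.
\item[(C4)] Triangles of perimeter less than $2\rho(K)$ satisfy the $\CAT(1)$ inequality. Consequently, local geodesics of length less than $\rho(K)$ are geodesics.
\end{enumerate}

The first assertion of (C4) is Alexandrov's patchwork \cite[II.4.9]{BH}, which applies because unique geodesics in $K$ depend continuously on their endpoints \cite[I.7.58]{BH}. The second follows as in \cite[II.1.4]{BH}.

\section{The first variation of a closed geodesic}
\label{s: variation}

This section proves the inequality on which the rest of the paper depends.

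\begin{prop}
\label{p: variation}
Let $B_0\le B_1$ be spherical angle matrices, and put $B_t=(1-t)B_0+tB_1$ for $t\in[0,1]$. Let $X$ be an $S$-complex, and let $c$ be a closed local geodesic in $X(B_{t_0})$. If $L(t)$ is the length of the same curve in $X(B_t)$, then $L'(t_0)\ge0$.
\end{prop}

The types define a folding map $X(B)\to\sigma(B)$, which is isometric on each simplex. It sends a geodesic to a kind of billiard path, which may bounce off faces of any codimension.

\begin{lemma}
\label{l: billiard}
Let $B$ be a spherical angle matrix, let $c$ be a unit speed local geodesic in $X(B)$, and let $x(u)\in\sigma(B)\subset\R^S$ be the image of $c(u)$. Then $x''=-x$ outside a discrete set of parameters. At each of these, the jump $\nu=x'(u+)-x'(u-)$ satisfies
\begin{enumerate}
\item $(B^{-1}\nu)_s=0$ whenever $x_s(u)>0$;
\item $B^{-1}\nu\ge0$.
\end{enumerate}
In particular, on any interval where $x_s>0$, the function $f=(B^{-1}x)_s$ is a positive solution of $f''+f=0$.
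\end{lemma}

\begin{proof}
By (C1), the curve $c$ is made of segments lying in simplices, and these fold to arcs of great circles. Fix a parameter $u$ at which two segments meet, and let $U=\{s:x_s(u)>0\}$. The point $c(u)$ is interior to a simplex with vertex types $U$. This simplex is a face of both simplices carrying the two segments.

Moving $c(u)$ within this face cannot shorten the curve. Hence $\nu$ is $G$-orthogonal to the tangent space of the face. It is also $G$-orthogonal to $x(u)$. Therefore $G(e_s,\nu)=0$ for all $s\in U$, which is (1).

Let $V=S\sm U$. For $s\in V$, the function $x_s$ is nonnegative and vanishes at $u$, so $\nu_s\ge0$. By (1), the vector $y=B^{-1}\nu$ is supported on $V$. Thus $B_V(y|_V)=\nu|_V\ge0$, and Lemma \ref{l: inverse} applied to $B_V$ gives (2).

Where $x_s>0$, the derivative of $f$ has no jumps by (1), and $f\ge (B^{-1})_{ss}\,x_s>0$ by Lemma \ref{l: inverse}.
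\end{proof}

\begin{cor}
\label{c: lower bound}
For each compact set of spherical angle matrices there is $r>0$ such that $\rho(X(B))\ge r$ whenever $B$ lies in the set, $X$ is connected, and $X(B)$ satisfies the link condition.
\end{cor}

\begin{proof}
By compactness, there is $r\in(0,1)$ such that every point of every $\sigma(B)$ has a coordinate which is at least $2r$. The coordinates $x_s=G(x,Be_s)$ are $1$-Lipschitz. So some coordinate stays positive along any closed local geodesic of length less than $2r$. Lemma \ref{l: billiard} would then give a positive periodic solution of $f''+f=0$, and there is none. Now apply (C3).
\end{proof}

\begin{proof}[Proof of Proposition \ref{p: variation}]
Write $B=B_{t_0}$ and $E=B_1-B_0\ge0$. Let $G_t$ be the inner product given by $B_t^{-1}$. Its derivative at $t_0$ is
$$\dot G(y,z)=-(B^{-1}y)\cdot E\,(B^{-1}z).$$
Let $x(u)\in\sigma(B)$ be the folded curve, with break points $x^{(i)}$ and jumps $\nu^{(i)}$. The square of the speed of its radial projection to $\sigma(B_t)$ is
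\begin{equation}
\label{e: speed}
\frac{G_t(x',x')\,G_t(x,x)-G_t(x,x')^2}{G_t(x,x)^2}.
\end{equation}
At $t=t_0$ the vectors $x$ and $x'$ are orthonormal. Therefore
$$L'(t_0)=\frac12\int\bigl(\dot G(x',x')-\dot G(x,x)\bigr)\,du.$$
Between break points we have $x''=-x$, so the integrand is the derivative of $\dot G(x,x')$. Since the curve is closed,
$$L'(t_0)=-\frac12\sum_i\dot G(x^{(i)},\nu^{(i)})
=\frac12\sum_i (B^{-1}x^{(i)})\cdot E\,(B^{-1}\nu^{(i)}).$$
Here $B^{-1}x^{(i)}\ge0$ by Lemma \ref{l: inverse}, and $B^{-1}\nu^{(i)}\ge0$ by Lemma \ref{l: billiard}. Every term is nonnegative.
\end{proof}

\section{Short circles survive a small change of metric}
\label{s: survive}

When the metric changes, an isometrically embedded circle usually ceases to be a geodesic. Here we show that its length still bounds $\rho$ from above, with no error term. The absence of an error term is what allows us to use a first order estimate.

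\begin{prop}
\label{p: survive}
Given $0<r<\ell_0<\pi$, there is $\epsilon>0$ with the following property. Let $K=X(B)$ be connected, with $B$ spherical. Suppose that $K$ satisfies the link condition and that $\rho(K)\ge r$. Let $c$ be a loop in $K$ of length $2\ell$, parametrized by arc length, where $r\le\ell\le\ell_0$. If
$$d(c(u),c(u'))\ge(1-\epsilon)|u-u'|\qquad\text{whenever } |u-u'|\le\ell,$$
then $\rho(K)\le\ell$.
\end{prop}

We straighten each half of $c$ by repeatedly taking midpoints. Write $\midp(y,y')$ for the midpoint of two points at distance less than $\rho(K)$.

\begin{lemma}
\label{l: midpoints}
Let $a\le\rho(K)/5$. Suppose that each of $y,z$ is within $2a$ of each of $y',z'$. Then
$$d\bigl(\midp(y,y'),\midp(z,z')\bigr)\le\frac{d(y,z)+d(y',z')}{2\cos a}.$$
\end{lemma}

\begin{proof}
On the convex ball of radius $2a$ about a point $o$ of the unit sphere, the map $p\mapsto\midp(o,p)$ has Lipschitz constant $\sin a/\sin 2a=1/(2\cos a)$. The triangles $yy'z'$ and $z'yz$ have perimeter at most $8a<2\rho(K)$. By (C4), we can compare each with a spherical triangle. This bounds the distances from $\midp(y,z')$ to $\midp(y,y')$ and to $\midp(z,z')$, and we add the two bounds.
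\end{proof}

\begin{proof}[Proof of Proposition \ref{p: survive}]
We first choose constants depending only on $r$ and $\ell_0$. Take an even integer $N\ge10\pi/r$. Take $\theta$ and $0<\delta\le r/10$ with
$$\ell_0/N+\delta<\theta<\pi/N.$$
Put $q=\cos\theta/\cos(\ell_0/N+\delta)<1$. For $0\le i\le N$, put $w_i=\cos((i-N/2)\theta)$. Then $0<w_0\le w_i\le1$ and $w_{i-1}+w_{i+1}=2w_i\cos\theta$.

Let $h=\ell/N\le r/10$ and $p_i=c(ih)$. The triangle $p_{i-1}p_ip_{i+1}$ has two sides of length at most $h$ and one of length at least $2(1-\epsilon)h$. By (C4), we may choose $\epsilon<1/2$, depending only on the constants above, so that
\begin{equation}
\label{e: almost}
d\bigl(p_i,\midp(p_{i-1},p_{i+1})\bigr)\le(1-q)\delta w_0\qquad(0<i<N).
\end{equation}

Let $\mathcal P$ be the set of sequences $y=(y_0,\dots,y_N)$ in $K$ with $y_0=p_0$, $y_N=p_N$, and $d(y_i,p_i)\le\delta w_i$ for all $i$. It is complete for the metric
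$$D(y,z)=\max_i d(y_i,z_i)/w_i.$$
For $y,z\in\mathcal P$ and $0<i<N$, Lemma \ref{l: midpoints} with $a=h+\delta$ gives
\begin{equation}
\label{e: contraction}
d\bigl(\midp(y_{i-1},y_{i+1}),\midp(z_{i-1},z_{i+1})\bigr)\le q\,w_i\,D(y,z).
\end{equation}
Taking $z=p$ and using \eqref{e: almost}, we see that $\midp(y_{i-1},y_{i+1})$ is within $\delta w_i$ of $p_i$.

Let $\Phi$ replace $y_i$ by the midpoint of its neighbours, first for all odd $i$, and then for all even $i$ with $0<i<N$. We have just seen that both steps preserve $\mathcal P$. Neither increases $\sum d(y_i,y_{i+1})$. By \eqref{e: contraction}, the map $\Phi$ is $q$-Lipschitz. So the iterates of $p$ converge to a fixed point $y$, in which each interior term is the midpoint of its neighbours. Joining consecutive terms gives a local geodesic from $c(0)$ to $c(\ell)$. It has length at most $\ell$, and its midpoint $y_{N/2}$ is within $\delta$ of $c(\ell/2)$.

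In the same way, the other half of $c$ gives a local geodesic with the same endpoints, of length at most $\ell$, whose midpoint is within $\delta$ of $c(3\ell/2)$. The two midpoints are distinct, since $(1-\epsilon)\ell>2\delta$. If $\rho(K)>\ell$, then both paths are geodesics by (C4). This contradicts the definition of $\rho(K)$.
\end{proof}

\section{Opening the dihedral angles}
\label{s: monotone}

We now prove the monotonicity theorem. We then extend it to a Euclidean starting point, and use it to delete types.

\subsection{Starting from a spherical simplex}

\begin{thm}[{\bf Monotonicity theorem}]
\label{t: monotone}
Let $X$ be an $S$-complex, and let $B_0\le B_1$ be spherical angle matrices. If $X(B_0)$ is $\CAT(1)$, then so is $X(B_1)$.
\end{thm}

\begin{proof}
We use induction on $|S|$. There is nothing to prove when $|S|\le1$, and we may assume that $X$ is connected. The matrices $B_t=(1-t)B_0+tB_1$ are spherical angle matrices for $t\in[0,1]$. The vertex links of $X(B_0)$ are $\CAT(1)$ by (C2). By induction, every $X(B_t)$ satisfies the link condition.

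Write $\rho(t)=\rho(X(B_t))$. Then $\rho(0)=\pi$, and Corollary \ref{c: lower bound} gives $r>0$ with $\rho(t)\ge r$ for all $t$. The metrics on the model simplex vary smoothly with $t$. Hence there is $C$ such that the identity map $X(B_t)\to X(B_{t'})$ is $e^{C|t-t'|}$-bi-Lipschitz.

Suppose that $\rho(1)<\pi$. Choose $b>0$ with $\ell_0=\rho(1)+2b<\pi$, and consider
$$J=\{t\in[0,1]:\rho(t)\le\rho(1)+b(1-t)\}.$$
This set contains $1$ but not $0$. For $t\in J$, use (C3) to choose an isometrically embedded circle of length $2\rho(t)$ in $X(B_t)$. Let $L_t(t')$ be its length in $X(B_{t'})$.

When $t'$ is close to $t$, this loop in $X(B_{t'})$ satisfies the hypotheses of Proposition \ref{p: survive} with the constants $r/2$ and $\ell_0$. Indeed, its half-length is within a factor $e^{C|t-t'|}$ of $\rho(t)\in[r,\ell_0-b]$. Also, the distance between two of its points is at least $e^{-2C|t-t'|}$ times the length of the shorter arc between them. So there is $\tau>0$, independent of $t\in J$, such that
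\begin{equation}
\label{e: compare}
2\rho(t')\le L_t(t')\le 2e^{C|t-t'|}\rho(t)\qquad\text{for } |t-t'|\le\tau.
\end{equation}

It follows from \eqref{e: compare} that $J$ is closed. Let $t>0$ be its least element. Proposition \ref{p: variation} gives $L_t'(t)\ge0$. So for $t'$ slightly less than $t$,
$$2\rho(t')\le L_t(t')\le2\rho(t)+2b(t-t')\le2\rho(1)+2b(1-t').$$
Thus $t'\in J$, which is a contradiction. Hence $\rho(1)=\pi$, and $X(B_1)$ is $\CAT(1)$ by (C3).
\end{proof}

\subsection{Starting from a Euclidean simplex}

\begin{prop}
\label{p: Euclidean start}
Let $X$ be an $S$-complex, and let $B_0\le B_1$ be angle matrices, with $B_0$ Euclidean and $B_1$ spherical. If $X(B_0)$ is $\CAT(0)$, then $X(B_1)$ is $\CAT(1)$.
\end{prop}

\begin{proof}
The matrix $B_t=(1-t)B_0+tB_1$ is spherical for $0<t\le1$. By (C2), and by Theorem \ref{t: monotone} applied to vertex links, each $X(B_t)$ satisfies the link condition. By (C3) and Theorem \ref{t: monotone}, it is enough to find one $t>0$ for which $X(B_t)$ contains no isometrically embedded circle.

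We check that $\sigma(B_t)$ converges to $\sigma(B_0)$ after rescaling. Let $\mu_t$ be the least eigenvalue of $B_t$. It is simple for small $t$, and we choose unit eigenvectors $v_t$ tending to the positive vector $v\in\ker B_0$. Then
$$G_t(y,z)=\mu_t^{-1}(v_t\cdot y)(v_t\cdot z)+H_t(y,z).$$
As $t\to0$, we have $\mu_t\to0$, and $H_t$ converges to a form whose restriction to $v^\perp$ is the metric of $\sigma(B_0)$. Parametrize $\sigma(B_t)$ radially by $\{x\ge0:v_t\cdot x=1\}$. By \eqref{e: speed}, a tangent vector $y$ to this slice has squared length
$$\mu_t\bigl(H_t(y,y)+O(\mu_t)\,y\cdot y\bigr),$$
uniformly over the slice. So for any $\lambda>1$ and all small $t$, the space $X(B_t)$ rescaled by $\mu_t^{-1/2}$ is $\lambda$-bi-Lipschitz to $X(B_0)$.

Take $\lambda$ with $\lambda^4<2$. Suppose that the rescaled space contains an isometrically embedded circle, of length $4a$. Four equally spaced points on it give a quadrilateral in $X(B_0)$ with sides at most $\lambda a$ and diagonals at least $2a/\lambda$. In a $\CAT(0)$ space, the sum of the squares of the diagonals is at most the sum of the squares of the sides; this follows from the four-point condition \cite[II.1.11]{BH}. Thus $8a^2/\lambda^2\le4\lambda^2a^2$, contrary to the choice of $\lambda$.
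\end{proof}

\subsection{Deleting types}

\begin{prop}
\label{p: deleting}
Let $X$ be an $S$-complex, and let $B$ be a spherical angle matrix. If $X(B)$ is $\CAT(1)$, then $X_T(B_T)$ is $\CAT(1)$ for every $T\subset S$.
\end{prop}

In general $X_T(B_T)$ does not carry the metric induced from $X(B)$. It does once the appropriate angles have been opened to $\pi/2$. We can then use the hemisphere argument from Gromov's flag criterion \cite{Gro}.

\begin{proof}
By induction, we may assume that $T=S\sm s$. The block matrix $B'=B_T\oplus(1)$ is a spherical angle matrix, and $B'\ge B$. So $X(B')$ is $\CAT(1)$ by Theorem \ref{t: monotone}. The facet $x_s=0$ of $\sigma(B')$ is $\sigma(B_T)$, so the path metric on the subcomplex $X_T$ is that of $X_T(B_T)$.

Consider a geodesic of length less than $\pi$ in $X(B')$, with endpoints in $X_T$. We have $((B')^{-1}x)_s=x_s$. By Lemma \ref{l: billiard}, the coordinate $x_s$ solves $f''+f=0$ wherever it is positive along the geodesic. It vanishes at both endpoints, so any maximal interval on which it is positive would have length $\pi$. Hence the geodesic stays in $X_T$. Thus $X_T$ is $\pi$-convex in a $\CAT(1)$ space, and it is $\CAT(1)$ in its path metric.
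\end{proof}

\section{Nonpositively curved splittings}
\label{s: splittings}

We return to a Coxeter system $(W,S)$ and the complex $\Delta$ of a building of this type. The goal of this section is the following theorem. Its hypotheses involve only the relators among the generators in $T$.

\begin{thm}
\label{t: splitting}
Let $T\subset S$ with $W_T$ infinite, and let $A\ge B^W_T$ be an angle matrix indexed by $T$. If $A$ is Euclidean, then $\Delta_T(A)$ is $\CAT(0)$. If $A$ is hyperbolic, then $\Delta_T(A)$ is $\CAT(-1)$.
\end{thm}

\begin{lemma}
\label{l: crossing}
Suppose that $W_T$ is infinite and irreducible, and let $B\ge B^W_T$ be a spherical angle matrix indexed by $T$. Then there is a Euclidean angle matrix $A$ with $B^W_T\le A\le B$.
\end{lemma}

\begin{proof}
The matrix $(1-t)B^W_T+tB$ is positive definite for $t=1$ but not for $t=0$. So the values $t\in[0,1]$ for which it is positive definite form an interval $(t_0,1]$ with $0\le t_0<1$. The matrix $A$ at $t_0$ is positive semidefinite and singular. Its entries are negative wherever those of $B^W_T$ are, so it is irreducible.
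\end{proof}

\begin{prop}
\label{p: building}
For every spherical angle matrix $B\ge B^W$, the complex $\Delta(B)$ is $\CAT(1)$.
\end{prop}

\begin{proof}
We use induction on $|S|$, and distinguish three cases.

If $W$ is finite, then $\Delta(B^W)$ is $\CAT(1)$ by (B3), and Theorem \ref{t: monotone} applies. This includes the case $|S|=1$.

Suppose that $W$ is reducible. Whenever $m_{ss'}=2$, we have $0=B^W_{ss'}\le B_{ss'}\le0$. So $B$ splits into blocks along with $W$. By (B2), the complex $\Delta(B)$ is a spherical join of two complexes of smaller rank. These are $\CAT(1)$ by induction, and hence so is their join \cite[II.3.15]{BH}.

Suppose finally that $W$ is infinite and irreducible. Lemma \ref{l: crossing} gives a Euclidean angle matrix $A$ with $B^W\le A\le B$. Each $A_{S\sm s}$ is spherical, so $\Delta(A)$ satisfies the link condition by (B1) and induction. It is simply connected by Proposition \ref{p: contractible}, and therefore $\CAT(0)$ by (C2). Now apply Proposition \ref{p: Euclidean start}.
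\end{proof}

\begin{proof}[Proof of Theorem \ref{t: splitting}]
By Proposition \ref{p: contractible} and (C2), we need only check the link condition. Take a vertex of type $s\in T$, and let $Y$ be its link in $\Delta$. By (B1), this is the complex of a building of type $(W_{S\sm s},S\sm s)$. The block matrix
$$B=A_{T\sm s}\oplus I_{S\sm T}$$
is a spherical angle matrix, and $B\ge B^W_{S\sm s}$. So $Y(B)$ is $\CAT(1)$ by Proposition \ref{p: building}. By Proposition \ref{p: deleting}, the complex $Y_{T\sm s}(A_{T\sm s})$ is $\CAT(1)$ as well. This is the link of the given vertex in $\Delta_T(A)$.
\end{proof}

\begin{cor}
\label{c: action}
If $S$ is not $(n+1)$-spherical, then there is $T\subset S$ with $2\le|T|\le n+1$ such that $\Delta_T$ has a piecewise Euclidean $\CAT(0)$ metric modelled on one simplex. Every type-preserving automorphism of $\Delta$ acts on it by isometries.
\end{cor}

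\begin{proof}
Let $T$ be a non-spherical subset of least cardinality. Then $W_T$ is irreducible. Lemma \ref{l: crossing}, with $B$ the identity matrix, gives a Euclidean angle matrix $A\ge B^W_T$. Apply Theorem \ref{t: splitting}.
\end{proof}

\begin{rmk}
If $T$ is any minimal non-spherical subset, then $W_T$ is generated by the reflections in the facets of a compact Euclidean or hyperbolic simplex \cite[Section 6.9]{Dav}. So we may also take $A=B^W_T$ in Theorem \ref{t: splitting}. For the Coxeter complex, this is the nonpositive curvature conjectured in \cite{Bar}.
\end{rmk}

\section{Fixed points}
\label{s: fixed points}

We can now state the main result in full.

\begin{mainthm}
Let $(W,S)$ be a Coxeter system with $S$ finite, and let $n\ge1$. The following are equivalent.
\begin{enumerate}
\item The set $S$ is $(n+1)$-spherical.
\item Every isometric action of $W$ on a complete $\CAT(0)$ space of covering dimension at most $n$ has a fixed point.
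\item The group $W$ has property $\FA_n$.
\item For no $d\le n$ does $W$ split nontrivially as a nonpositively curved $d$-simplex of special subgroups.
\end{enumerate}
\end{mainthm}

The implication from (1) to (2) is Barnhill's argument, which we repeat. It uses the following form of Helly's theorem.

\begin{thm}[see \cite{Far}, \cite{Iv}]
\label{t: Helly}
Consider a finite family of closed convex subsets of a complete $\CAT(0)$ space of covering dimension at most $n$. If every subfamily with at most $n+1$ members has a common point, then the whole family has a common point.
\end{thm}

\begin{proof}[Proof of the Sharp Fixed Point Theorem for Coxeter Groups]
Assume (1), and consider an action as in (2). The fixed sets of the generators are closed and convex. Any $n+1$ or fewer of them meet, since a finite group has a fixed point \cite[II.2.8]{BH}. Theorem \ref{t: Helly} gives (2).

Statement (3) is a special case of (2). It implies (4), because in Definition \ref{d: splitting} every point stabilizer is a proper subgroup.

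Finally, suppose that (1) fails. Apply Corollary \ref{c: action} to the Coxeter complex. The action of $W$ on $\Delta_T$ is a splitting as in Definition \ref{d: splitting}, of dimension $|T|-1\le n$. So (4) fails.
\end{proof}

\begin{exa}
Let $S$ be the vertex set of the complete bipartite graph $K_{p,p}$, where $p\ge2$. Put $m_{ss'}=3$ for adjacent vertices and $m_{ss'}=2$ for other distinct pairs. Any three generators generate a finite group, while a square generates the affine group $\widetilde A_3$. So $W$ has $\FA_2$, and it acts without a fixed point on a $3$-dimensional $\CAT(0)$ complex. Its Davis complex has dimension at least $p$.
\end{exa}

The next theorem was proved for $n=1$ in \cite{MT}, and the question in higher dimensions goes back to \cite{Bar}.

\begin{thm}
\label{t: subgroups}
Every subgroup of $W$ with property $\FA_n$ is conjugate into $W_U$ for some $(n+1)$-spherical $U\subset S$. The maximal subgroups with property $\FA_n$ are exactly the conjugates of the groups $W_U$, where $U$ is a maximal $(n+1)$-spherical subset.
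\end{thm}

\begin{proof}
Let $H\le W$ have $\FA_n$. Choose $U$ of least cardinality such that a conjugate $H'$ of $H$ lies in $W_U$. Suppose that $U$ is not $(n+1)$-spherical, and apply Corollary \ref{c: action} to the Coxeter complex of $(W_U,U)$. The group $H'$ fixes a point of the resulting complex. It preserves types, so it fixes a vertex. Hence it is conjugate into some $W_{U\sm s}$, contrary to the choice of $U$. This proves the first assertion. Since $W_U$ has $\FA_n$ for every $(n+1)$-spherical $U$, each maximal $\FA_n$ subgroup has the stated form.

Conversely, let $U$ be a maximal $(n+1)$-spherical subset, and suppose that $W_U\le H$, where $H$ has $\FA_n$. Then $H\le wW_Vw^{-1}$ for some $w\in W$ and some $(n+1)$-spherical $V$. Without changing $wW_Vw^{-1}$, we may take $w$ of least word length in $W_UwW_V$. Then word lengths add in every product $gw$ with $g\in W_U$, and in every product $wg'$ with $g'\in W_V$.

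Suppose that $w\ne1$. Choose $s\in S$ which shortens $w$ on the left; then $s\notin U$. Let $P\subset U$ be spherical, and let $g$ be the longest element of $W_P$. We have $gw=wg'$ with $g'\in W_V$. Since lengths add on both sides, every element of $P\cup\{s\}$ shortens $gw$ on the left. The generators which shorten a given element form a spherical set \cite[Lemma 4.7.2]{Dav}, so $P\cup\{s\}$ is spherical. Hence $U\cup\{s\}$ is $(n+1)$-spherical, which contradicts maximality.

So $w=1$ and $U\subset V$. Maximality gives $U=V$, and therefore $H=W_U$.
\end{proof}

\begin{cor}
\label{c: KM}
Let $\Gamma$ act on a building of type $(W,S)$, preserving types and transitively on chambers. If $\Gamma$ has property $\FA_n$, then $S$ is $(n+1)$-spherical. If $\Gamma$ is a split Kac--Moody group over a finite field, in the sense of \cite{Tits}, with Weyl group $(W,S)$, then $\Gamma$ has property $\FA_n$ if and only if $S$ is $(n+1)$-spherical.
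\end{cor}

\begin{proof}
The group $\Gamma$ is transitive on the vertices of each type, and there are at least two of each type. So it fixes no point of any $\Delta_T$. The first assertion now follows from Corollary \ref{c: action}.

A split Kac--Moody group acts in this way on its positive building. It is generated by its standard Levi subgroups of rank one, which are indexed by $S$. Over a finite field, those indexed by a spherical subset generate a finite group; see \cite[Chapter 8]{AB}. If $S$ is $(n+1)$-spherical, we apply Theorem \ref{t: Helly} to their fixed sets.
\end{proof}

\end{document}
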